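\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}
\title{Exact survival asymptotics for a critical\\ lattice population in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A critical branching process in random environment dies out. We consider binary branching in the same kind of environment on $\mathbb Z$, with at most one individual per site. This is oriented percolation with random layers. If bad generations are rare and severe, we prove that at the critical point the probability of surviving $n$ generations equals $\theta\,(1+(2+o(1))/\log n)$ with $\theta>0$. The constant $2$ does not depend on the law of the environment. Late extinction is caused by bottlenecks, which merge on all time scales. We show that their sizes obey the Derrida--Retaux coalescence equation in the limit, and we identify the solution by a Liouville theorem.
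\end{abstract}

\section{Introduction and main results}

In a branching process in random environment (BPRE) all individuals of a generation share one random offspring law. The exact decay of the survival probability is a central question of the theory. In the critical case with finite variance it is of order $n^{-1/2}$, see \cite{ko,agkv}. Afanasyev, B\"oinghoff, Kersting and Vatutin \cite{abkv} treat a second borderline, the intermediately subcritical case, where survival is governed by bottlenecks. These results rely on independent reproduction, which makes the logarithm of the conditional mean a random walk. We answer the same question for a population whose individuals compete for space, so that no such random walk exists.

Let $\Pi=(p_t)_{t\in\mathbb Z}$ be i.i.d.\ with values in $(0,1]$. Given $\Pi$, the sites $(x,t)\in\mathbb Z^2$ are independently \emph{open} with probability $p_t$. Put $\eta_0=\{0\}$ and
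\[ \eta_t=\bigcup_{x\in\eta_{t-1},\ (x,t)\text{ open}}\{x,x+1\}. \]
Thus an individual has two children or none, and children on the same site are identified. Without this identification $|\eta_t|$ would be a BPRE. We write $\PP_\Pi,\EE_\Pi$ for conditioning on $\Pi$, and
\[ \zeta=\min\{t:\eta_t=\emptyset\},\qquad \theta_n=\PP_\Pi(\zeta>n),\qquad \Theta=\PP_\Pi(\zeta=\infty),\qquad\theta=\EE[\Theta]. \]

\paragraph{Assumption A1.} {\em The process is critical: for some $q>0$ the law of $p_1$ is carried by $[q,1]$ and, in the weak topology on such laws, lies on the boundary of the set $\{\theta>0\}$.}

\paragraph{Assumption A2.} {\em $\EE[1/p_1]\le 1+\varepsilon_0$, where $\varepsilon_0>0$ is the absolute constant of Lemma \ref{surv}.}

\medskip
The main example is the model of Kesten, Sidoravicius and Vares \cite{ksv}, in which $p_1=p_B$ with probability $\delta$ and $p_1=p_G$ otherwise. They prove that $\delta_c=\sup\{\delta:\theta>0\}$ is positive if $p_G$ is supercritical and $p_B>0$. Leproult and Vares \cite{lv} treat the case of a critical $p_B$. If $p_G$ is close to $1$ and $p_B$ is small, then A1 and A2 hold at $\delta=\delta_c$, as we check after Lemma \ref{stop}.

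\begin{theorem}\label{main}
Under Assumptions A1 and A2 we have $\theta>0$ and, as $n\to\infty$,
\[ \PP(\zeta>n)=\theta\Big(1+\frac{2+o(1)}{\log n}\Big). \]
\end{theorem}

Equivalently, $\PP(\zeta<\infty\mid\zeta>n)\sim2/\log n$. In particular, given $n<\zeta<\infty$, the ratio $\log n/\log\zeta$ is asymptotically uniform on $(0,1)$. In a constant environment the critical process dies out \cite{bg}, as does the critical BPRE. Survival at criticality is familiar from inverse square percolation \cite{an}.

The closest earlier work is the non-rigorous renormalization group of Vojta and Hoyos \cite{vh,bvh} for the contact process with temporal disorder. It yields a Kosterlitz--Thouless flow and the prediction that the critical survival probability tends to $0$ like $1/\log n$. Simulations of related models have also been fitted by power laws \cite{je,sh}. Under our assumptions the inverse logarithm does appear, but as the correction to a positive limit and with a universal coefficient.

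The second theorem concerns the survival probability given the environment.

\begin{theorem}\label{order}
Under Assumptions A1 and A2 there are $0<c<C<\infty$ such that for $0<x\le1$ and large $n$
\[ cx\le\PP(\Theta\le x)\le Cx,\qquad c\log n\le\EE[1/\theta_n]\le C\log n. \]
\end{theorem}

The third theorem describes the bottlenecks. Let $F_n(R)$ be the probability, given $\Pi$, that $R$ adjacent individuals have descendants after $n$ generations, and define $L_n$ by
\[ 1/L_n=-\lim_{R\to\infty}R^{-1}\log(1-F_n(R)). \]
If $L_n$ is much larger than $n$, it is the mean distance between the surviving families. Let $v$ be the a.s.\ limit of $\operatorname{diam}(\eta_n)/n$ on $\{\zeta=\infty\}$. We shall see that $v$ is a positive constant.

\begin{theorem}\label{profile}
Under Assumptions A1 and A2, for every bounded continuous $\varphi$,
\[ \frac{\log n}{vn}\,\EE\Big[L_n\,\varphi\Big(\frac{\log (L_n/n)}{\log n}\Big);L_n\ge n\Big]\ \to\ \int_0^\infty\varphi(x)\,2e^{-2x}\,dx. \]
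\end{theorem}

The proofs have two parts. First we obtain the orders of magnitude, by combining a necessary and a sufficient condition for survival with a spatial version of Agresti's bound \cite{ag}. Then we show that bottlenecks of sizes $L'$ and $L''$ at temporal distance $\ell$ act as one of size $L'L''/(v\ell)$. On the logarithmic scale this leads to the equation $\partial_sf=\partial_xf+f*f$, which Derrida and Retaux \cite{dr} derived for a hierarchical model of depinning. Its exponential solutions are known and follow a Kosterlitz--Thouless flow \cite{dr,hmp}, but it has other self-similar solutions too \cite{cdds}. The bounds of the first part single out the exponential one. Planarity and A2 are essential to the argument, and we make no claim about higher dimensions or weak disorder.

Section 2 contains results on oriented paths, and Theorem \ref{order} is proved in Section 3. Section 4 deals with the merging of bottlenecks. Theorems \ref{main} and \ref{profile} are proved in Section 5.

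\section{Results on oriented paths}

In this section $p_1$ has an arbitrary law on $[q,1]$. We put
\[ \pi_n=\PP(\zeta\le n),\quad y_n=\PP(n<\zeta<\infty),\quad u_n=\tfrac1n\EE[\zeta;\zeta\le n],\quad h_n=\EE[1/\theta_n], \]
and fix $K=2^{12}$ and $\varepsilon_1=1/(1000K^2)$. A number is \emph{dyadic} if it is a power of $2$.

\paragraph{2.1 Basic inequalities}
An \emph{open path in} $(s,t]$ is a sequence of open sites $(x_i,i)$, $s<i\le t$, with $x_{i+1}-x_i\in\{0,1\}$. It starts at $x_{s+1}$ and ends at $x_t$. Let $\theta_{s,t}$ and $\rho_{s,t}$ be the $\PP_\Pi$-probabilities that such a path starts, respectively ends, at $0$. Let $M_{s,t}$ be the $\PP_\Pi$-mean number of descendants at time $t$ of one individual at time $s$. All three equal $1$ if $s=t$.

The \emph{reversal} $(x,i)\mapsto(-x,s+t+1-i)$ preserves $\PP$ and interchanges $\theta$ and $\rho$. It preserves the mean number of ends reached from a given start, and so changes $M$ by at most a factor $2$. By the Markov property and union bounds, for $s\le t\le u$ with $s<u$,
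\begin{equation}\label{basic}
\begin{gathered}
\theta_{s,u}\ge\theta_{s,t}\theta_{t,u},\qquad \theta_{s,t}M_{t,u}\le M_{s,u}\le M_{s,t}M_{t,u},\\
M_{s,u}\le2(u-s)\theta_{s,t}\rho_{t,u},\qquad \rho_{s,u}\le(u-s)\theta_{s,u}.
\end{gathered}
\end{equation}
Note also that $u_n\to0$ and
\[ \pi_{2n}\le2\pi_n,\qquad \PP(n<\zeta\le2n)\le2u_{2n},\qquad u_{2n}\le\tfrac12u_n+\PP(n<\zeta\le2n). \]

Define $F_{s,t}(R)$ and $L_{s,t}$ for the interval $(s,t]$ as in Section 1, with $L_{s,s}=0$. If $V$ consists of $R$ adjacent sites in one layer of $(s,t]$, then
\begin{equation}\label{void}
e^{-(R+t-s)/L_{s,t}}\le\PP_\Pi(\text{no open path in $(s,t]$ meets }V)\le e^{-R/L_{s,t}}.
\end{equation}
Indeed, the negative logarithm $g(R)$ of this probability is subadditive by Harris' inequality, and $g(j(R+t-s))\ge jg(R)$ by independence. The limit of $g(R)/R$ does not depend on the layer, because paths move by less than $t-s$. Hence $L$ is invariant under reversal and increases with the interval. Moreover, if $N\ge1$ and $u-s\le2N$, then
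\begin{equation}\label{comp}
L_{s,u}\le12(L_{s,t}\vee N)/\theta_{t,u},\qquad L_{s,u}\le12(L_{t,u}\vee N)/\rho_{s,t}.
\end{equation}
For the first bound take $R=\lceil L_{s,t}\vee N\rceil$ and note that $\frac12\theta_{t,u}\le F_{s,u}(R)\le3R/L_{s,u}$. The second follows by reversal.

Let $D_t$ be the leftmost end of an open path in $(0,t]$ starting in $[0,\infty)$, with $D_0=0$. Let $t-1-D_t'$ be the rightmost end of one starting in $(-\infty,0]$. Given $\Pi$, the processes $D$ and $D'$ are non-decreasing and have the same law. Pointwise minima and maxima of open paths are open paths. This gives two standard facts (cf.\ \cite{du}):
\begin{itemize}
\item[(P1)] If $\zeta=t$, then $D_t+D_t'\ge t$.
\item[(P2)] Suppose that an open path in $(s,t]$ starts in $X\subset[a,b]$. Let $l$ be the leftmost end reached from $[b,\infty)$ and $r$ the rightmost end reached from $(-\infty,a]$. Then every end in $[l,r]$ of an open path in $(s,t]$ is reached from $X$.
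\end{itemize}
Restarting at time $s$ from $[D_s,\infty)$ shows that $(D_{s+t}-D_s)_{t}$ dominates a copy of $D$ independent of the past. By Liggett's subadditive ergodic theorem \cite{li} (see \cite{lv} for this application), $D_t/t$ converges a.s.\ to a constant $\alpha\in[0,\infty]$. Thus $v=1-2\alpha$.

\paragraph{2.2 An estimate of Agresti type}

\begin{lemma}\label{agr}
For $t\ge1$ we have $\EE_\Pi[D_t-D_{t-1}]\le(1-p_t)/\rho_{0,t}$.
\end{lemma}

\begin{proof}
Fix $\Pi$, and for the moment declare layer $t$ open. The set $\xi$ of ends of open paths in $(0,t]$ is then stationary and ergodic with density $\rho_{0,t}/p_t$. The ends reached from $[0,\infty)$ form $\xi\cap[D_{t-1},\infty)$. We claim that $\xi\cap(y,\infty)$ is stochastically larger under $\PP''=\PP_\Pi(\cdot\mid D_{t-1}=y)$ than under $\PP'=\PP_\Pi(\cdot\mid y\in\xi)$.

We use the resampling chain of van den Berg, H\"aggstr\"om and Kahn \cite{bhk}, as Andjel and Gray \cite{ang} do for similar comparisons. Let $\lambda$ and $\gamma$ be the leftmost and rightmost open paths ending at $y$, where under $\PP''$ only starts in $[0,\infty)$ are admitted. Given $\lambda$, the sites strictly to its right have their original product law under both measures. Given $\gamma$, the sites strictly to its left have the product law under $\PP'$. Under $\PP''$ they are conditioned on a decreasing event, so they are stochastically smaller.

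Resampling the two sides in turn defines, for each measure, a Markov chain $\gamma\to\lambda\to\gamma\to\cdots$. Couple the chains so that the left sides are ordered and the right sides agree. If $\gamma'\le\gamma''$, then $\lambda''\wedge\gamma'$ is open in the first chain, whence $\lambda'\le\lambda''$. If $\lambda'\le\lambda''$, then for the new path $\gamma'$ the path $\gamma'\vee\lambda''$ is open in the second chain, whence $\gamma'\le\gamma''$ again.

Start the second chain in equilibrium and the first from the leftmost possible path. The first chain converges to equilibrium, since from every state it jumps to the vertical path with positive probability. Therefore $\lambda$ lies stochastically further right under $\PP''$. Given $\lambda$, the set $\xi\cap(y,\infty)$ consists of the ends beyond $y$ of paths $\ge\lambda$ which are open off $\lambda$. This set increases with $\lambda$, and the claim follows.

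By Kac's lemma the $j$th point of $\xi$ after $y$ has mean distance $jp_t/\rho_{0,t}$ from $y$ under $\PP'$. Finally $D_t$ is the $j$th point after $D_{t-1}$, where the number $j$ of closed sites to be skipped is independent of $\xi$ and has mean $(1-p_t)/p_t$.
\end{proof}

\begin{lemma}\label{early}
For all $n$ we have $\pi_n\le8\,(\EE[1/p_1]-1)\,h_{2n}$.
\end{lemma}

\begin{proof}
Since $\rho_{0,t}\ge p_t\rho_{0,t-1}$, Lemma \ref{agr} gives $\EE D_{2n}\le2n(\EE[1/p_1]-1)h_{2n}$. Call $s\in[0,n)$ steep if $D_t-D_s\ge(t-s)/2$ for some $t\in(s,s+n]$. By restarting and (P1), each $s$ is steep with probability at least $\pi_n/2$. Covering the steep times from left to right by disjoint intervals $[s,t)$ of this kind shows that there are at most $2D_{2n}$ of them.
\end{proof}

\paragraph{2.3 Sudden bottlenecks}
The next proof uses a finite horizon form of Kuczek's break points \cite{ku}.

\begin{lemma}\label{var}
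{\rm(a)} The sum $\sum_{0\le s<n}(1-\theta_{s,s+m})$ has mean $n\pi_m$ and variance at most $2n\EE[\zeta\wedge n;\zeta\le m]$.

{\rm(b)} If $\pi_n\le1/(6K)$, then $\PP(D_{2n}\ge n/K)\le24K^2u_n$.
\end{lemma}

\begin{proof}
Let $I_s$ indicate that the individual at $D_s$ at time $s$ has no descendants at time $s+m$. Then $\EE_\Pi I_s=1-\theta_{s,s+m}$. As $I_{s+j}$ is independent of everything up to time $s+j$, we have $\operatorname{Cov}(I_s,I_{s+j})\le\PP(j<\zeta\le m)$. This gives the variance bound for $\sum_{s<n}I_s$, hence also for its conditional mean.

For (b) take $m=n$. By Chebyshev's inequality $\sum_{s<3n}I_s<n/K$ except with probability $24K^2u_n$. If $I_s=0$, then $D_t-D_s\le t-s-1$ for $s<t\le s+n$. Applying this between successive zeros of $I$, beginning with one in $[0,n)$, gives $D_{3n}-D_n\le\sum_{s<3n}I_s$ on that event. Now restart at time $n$.
\end{proof}

Let $n\ge K$ be dyadic, $r=n/K$ and $G_t(j)=\PP_\Pi(D_t\ge j)$. We call $t$ \emph{sudden at scale $n$} if $G_{t-1}(r)\le\frac12$ and $G_t(8r)>\frac78$. Put
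\[ b_n=\PP(\text{some $t\le2n$ is sudden at scale }n),\qquad d_n=\PP\big(\min_{1\le t\le2n}\rho_{0,t}\le K/n\big). \]

\begin{lemma}\label{contr}
If $t$ is sudden at scale $n$, then
\begin{equation}\label{sudden}
\rho_{0,t}\le1/(5r)\quad\text{and}\quad\theta_{s,t}\le\tfrac14\ \text{ for }(t-r)^+\le s<t.
\end{equation}
In particular $b_n\le d_n$. If $\pi_{2n}\le\varepsilon_1$, then
\begin{equation}\label{rec}
u_{2n}\le\tfrac35u_n+b_n,\qquad b_n\le48K^2u_n.
\end{equation}
\end{lemma}

\begin{proof}
The event $D_t\ge j$ means that no open path in $(0,t]$ stays in the strip $[0,j)$. Disjoint strips are independent, so
\begin{equation}\label{nbu}
G_t(ij)\le G_t(j)^i.
\end{equation}
At a sudden time therefore $\EE_\Pi D_{t-1}\le2r$, while $\EE_\Pi D_t\ge7r$. Lemma \ref{agr} gives the first part of \eqref{sudden}. The second follows from $\frac18>1-G_t(8r)\ge(1-G_s(r))\theta_{s,t}$.

Let $\sigma\le\sigma'$ be the first times at which $G_t(r)>\frac12$ and $G_t(8r)>\frac78$ respectively. Lemma \ref{var}(b) gives $b_n\le\PP(\sigma\le2n)\le48K^2u_n$. If $n<\zeta\le2n$, then $\zeta$ is sudden, or $\sigma<\zeta$, or $\zeta<\sigma'$. Following one individual from time $\sigma$ shows that the second case has probability at most $\PP(\sigma\le2n)\pi_{2n}$. By (P1) and \eqref{nbu}, with $t=(\sigma'-1)\wedge2n$, the third has $\PP_\Pi$-probability at most
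\[ 2G_t(n/2)\le2G_t(8r)^{K/16}\le2(\tfrac78)^{K/16-1}G_{2n}(r). \]
Thus $\PP(n<\zeta\le2n)\le b_n+48K^2\big(\varepsilon_1+(\frac78)^{K/16-1}\big)u_n\le b_n+u_n/10$.
\end{proof}

\paragraph{2.4 Ladder times}
Let $U_1,U_2,\ldots$ be uniform on $[\frac14,\frac12]$ and independent of each other and of the process. Put $\tau_0=0$ and $\tau_{i+1}=\min\{t:\theta_{\tau_i,t}\le U_{i+1}\}$. The steps $\tau_{i+1}-\tau_i$ are i.i.d.\ until one of them is infinite. We have $\theta_{\tau_i,t}>\frac14$ for $t<\tau_{i+1}$, further $\theta_{\tau_i,\tau_{i+1}}\ge q/4$, and
\[ \PP(m<\tau_1\le n)\le4\PP(m<\zeta\le n). \]
If $\pi_n\le\frac18$, a ladder time $\tau_i\le n$ is the last one up to $n$ with conditional probability at least $\frac12$. Hence
\begin{equation}\label{ladder}
\sum_{i\ge0}\EE[1/\theta_{0,\tau_i};\tau_i\le n]\le2h_n.
\end{equation}

\begin{lemma}\label{sl}
Fix $m$ and let $g_i=\EE[1/\theta_{0,\tau_i};\text{the first $i$ steps are at most }m]$. If $\pi_{jm}\le\frac18$, then $\sum_{i\le j}g_i\le2h_{jm}$, and for $n\ge m$
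\[ h_n\le8h_{jm}+\big(32q^{-1}h_{jm}\PP(m<\zeta\le n)+g_j\big)h_n. \]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{ladder}. If the first $j$ steps are at most $m$, use $\theta_n\ge\theta_{0,\tau_j}\theta_{\tau_j,\tau_j+n}$. Otherwise let step $i+1\le j$ be the first one exceeding $m$. If it exceeds $n$, then $\theta_n\ge\theta_{0,\tau_i}/4$. If not, then $\theta_n\ge\theta_{0,\tau_i}(q/4)\theta_{\tau_{i+1},\tau_{i+1}+n}$. Take expectations of the reciprocals and use independence.
\end{proof}

\section{Proof of Theorem \ref{order}}

From now on A1 and A2 are in force. We write $f\lesssim g$ if $f\le Cg$, where $C$ may depend on the law of $p_1$. We begin with a necessary condition for survival, whose proof does not use A2.

\begin{lemma}\label{stop}
For every bounded stopping time $\tau$ of $(p_t)_{t\ge1}$ we have $\EE[1/M_{0,\tau}]\le1$.
\end{lemma}

\begin{proof}
By backward induction, the supremum over $\tau\le m$ is continuous in the law of $p_1$. By A1 it therefore suffices to treat laws with $\theta>0$.

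Suppose that $\tau\le m$ violates the bound. Then $\EE[M_{0,\tau}^{-a}]=e^{2c}>1$ for some $a\in(0,1)$. Apply the rule $\tau$ repeatedly, and let $S_i$ be the sum of the first $i$ values of $-\log M$. As $|S_i|=O(i)$ and $\EE e^{aS_i}=e^{2ci}$, for large $i$ there is an integer $j$ with $e^{aj}\PP(S_i\ge j)\ge e^{ci}$. In particular $j\ge ci$. Among $J=\lceil e^{aj}\rceil$ successive groups of $i$ repetitions, one has sum at least $j$ with probability tending to $1$. At the end $t$ of this group $M_{0,t}\le(Jim+1)e^{-j}$ by \eqref{basic}. This bound tends to $0$, so $\Theta=0$ a.s., a contradiction.
\end{proof}

In the example of Section 1, the choice $\tau=1$ gives $\delta\le2p_B$ whenever $\theta>0$. Thus $\delta_c<1$ for small $p_B$, and A1 holds at $\delta_c$. Now stop at the first bad layer, or at time $\lfloor1/\delta_c\rfloor$. Since $M_{0,t}\le2tp_t$, we get $\delta_c\log(1/\delta_c)\le2ep_B$. Hence $\delta_c/p_B\to0$ as $p_B\to0$, and A2 holds as stated.

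Lemma \ref{stop} and \eqref{basic} have two further consequences:
\begin{equation}\label{dips}
h_n\le2\sqrt n,\qquad\sum_{m\ge n,\ m\text{ dyadic}}d_m\le\frac{16K}{h_n}\quad\text{if }n\ge K,\ h_n\ge16K.
\end{equation}
For the first use $M_{0,2n}\le4n\theta_{0,n}\rho_{n,2n}$. For the second, stop at the first $t>n$ with $t\rho_{n,t}\le4K$, truncated at an arbitrary bound. Since this time is independent of $\theta_{0,n}$, such a $t$ exists with probability at most $8K/h_n\le\frac12$. It does exist on each of the events $\{\min_{2m<t\le4m}\rho_{2m,t}\le K/m\}$, and these are independent with probabilities $d_m$.

\begin{lemma}\label{surv}
If $\varepsilon_0$ is a sufficiently small absolute constant, then $1-\theta\le\varepsilon_1/32$ and $v\ge1-1/K$.
\end{lemma}

\begin{proof}
Let $n_0$ be the least dyadic number with $h_{n_0}>\varepsilon_0^{-1/2}$. If there is none, Lemma \ref{early} bounds $1-\theta$. Otherwise $n_0\ge K$, because $h_n\le(1+\varepsilon_0)^n$, and $\pi_{n_0}\le4\pi_{n_0/4}\le32\sqrt{\varepsilon_0}$. Suppose that $\pi_n\le\varepsilon_1/32$ for a dyadic $n\ge n_0$. Summing \eqref{rec} over dyadic scales and using \eqref{dips}, we get
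\[ \sum_{n_0\le m\le2n}u_m\le\tfrac52(32+16K)\sqrt{\varepsilon_0}. \]
Thus $\pi_{2n}\le(192+80K)\sqrt{\varepsilon_0}\le\varepsilon_1/32$, and induction gives the first claim. Then Lemma \ref{var}(b) shows $\alpha\le1/(2K)$.
\end{proof}

Next we use that the law of $p_1$ is also a limit of laws with $\theta=0$.

\begin{lemma}\label{finite}
There is $c>0$ such that $u_m\,h_{m^3}^2\ge c$ for all large dyadic $m$.
\end{lemma}

\begin{proof}
In this proof the constants depend only on $q$. Suppose that the bound fails for a large $m$, and write $H=h_{m^3}$. By continuity, all laws in a neighbourhood of the given one satisfy
\[ u_mH^2<c,\qquad H<3m^{3/2},\qquad\pi_{m^3}<\varepsilon_1/16. \]
We show that, if $c$ is small, these inequalities imply $\theta>0$. This contradicts A1.

\emph{Step 1.} Let $p^*=\PP(\rho_{0,i}\le\frac14\text{ for }1\le i\le m)$. We claim $mp^*\le32u_m$. Let $X$ count the $t\in(m,2m]$ with $\theta_{s,t}\le\frac14$ for all $s\in[t-m,t)$. By reversal $\EE X=mp^*$. After one such $t$, a further one requires $\theta_{t,t+m}\le\frac14$, which has probability at most $\frac12$. So $\EE X\le2\PP(X\ge1)$. If $X\ge1$, then $\sum_{s<2m}(1-\theta_{s,s+m})\ge\frac34m$. By Lemma \ref{var}(a) this has probability at most $16u_m$.

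\emph{Step 2.} Let $l\ge4Km$ be dyadic and $r=l/K$. By \eqref{sudden} and reversal, the probability that a given $t\le2l$ is sudden at scale $l$ is at most
\[ \PP\big(\theta_{0,t}\le\tfrac1{5r},\ \rho_{0,i}\le\tfrac14\text{ for }1\le i\le t\wedge r\big). \]
Let $w=m\wedge\min\{i:\theta_{0,i}\le1/(4m)\}$. On the displayed event $w\le t\wedge r$. As $\theta_{0,w}\ge q/(4m)$, the event forces $\theta_{w,w+2l}\le m/(qr)$. The event that $\rho_{0,i}\le\frac14$ for $1\le i\le w$ is determined at time $w$, and by the last bound in \eqref{basic} it implies the same for all $1\le i\le m$. Hence $b_l\le2lp^*\PP(\theta_{2l}\le Km/(ql))$. Summing over dyadic $l$ and using Step 1,
\[ \sum_{4Km\le l\le S}b_l\lesssim u_mh_{2S}. \]

\emph{Step 3.} We prove by induction on $n\ge m^3$ that $h_n\le16H$ and $\pi_n\le\varepsilon_1/8$. Assume this for $n-1$, and choose a dyadic $S$ with $2S\le n-1<4S$. Then \eqref{rec} applies at all scales up to $2S$. We use Step 2 for the scales in $[4Km,S]$, and $u_{2l}\lesssim u_l$ for the boundedly many others in $[m,2S]$. This gives
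\[ \PP(m<\zeta\le n)\le2\sum_{m\le l\le4S}u_l\lesssim u_mH\le c/H. \]
Hence $\pi_n\le\varepsilon_1/8$. In Lemma \ref{sl} we can choose $1\le j\le m^2$ with $g_j\le2H/m^2\le\frac14$, and obtain $h_n\le8H+\frac12h_n$.
\end{proof}

\begin{lemma}\label{kill}
For integers $w\ge m\ge1$ with $w$ large,
\begin{equation}\label{kill1}
\EE[e^{-3w/L_w}]\lesssim\PP(w<\zeta\le2w),\qquad\PP(L_m\ge w)\lesssim\frac mw\,\PP(w<\zeta\le2w).
\end{equation}
For large dyadic $n$, dyadic $x\le1/(32K)$ and $w=n/(8Kx)$,
\begin{equation}\label{kill2}
d_n\,\PP(\theta_n\le x)\lesssim x\,\PP(w<\zeta\le2w).
\end{equation}
\end{lemma}

\begin{proof}
The event $\zeta>w$ has probability at least $\theta$ and is independent of the later layers. Since $\eta_t\subset[0,t]$, the first bound follows from \eqref{void}. Likewise, if one of $\lfloor w/m\rfloor$ disjoint intervals of length $m$ in $(w,2w]$ has $L\ge w$, then the population dies by time $2w$ with conditional probability at least $e^{-4}$. As $\PP(w<\zeta\le2w)\to0$, the second bound follows.

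Let $t$ be the first time with $\rho_{0,t}\le K/n$. With probability $d_n\PP(\theta_n\le x)$ we have $t\le2n$ and $\theta_{t,t+n}\le x$. A union bound over the position in layer $t$ then gives $F_{0,3n}(2n)\le4n\rho_{0,t}\cdot2x\le8Kx$. So $L_{3n}\ge w$ by \eqref{void}, and \eqref{kill1} yields \eqref{kill2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
Write $u(k),h(k),y(k),d(k)$ for the values at $n=2^k$, with $k$ large.

\emph{Step 1: upper bounds on $y$ and $u$.} Lemma \ref{finite} shows that $h(k)\to\infty$. From \eqref{rec} and \eqref{dips},
\begin{equation}\label{tail}
y(2k)\lesssim\sum_{j\ge2k}u(j)\lesssim(\tfrac35)^k+\frac1{h(k)}\lesssim\frac1{h(k)}.
\end{equation}
By Lemma \ref{finite} the sum is at least $ck/h(9k)^2$. So $(h(9k)/9k)^2\gtrsim h(k)/k$, and iteration gives $h(k)\gtrsim k$. Summing \eqref{kill2} over $x$ gives $d(k)\lesssim y(k)/h(k)$. With \eqref{tail} and \eqref{rec} we obtain $y(k)\lesssim1/k$ and $d(k),u(k)\lesssim1/k^2$. Consequently
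\begin{equation}\label{haz}
u_n\lesssim\frac1{\log^2n},\qquad\PP(m<\zeta\le n)\lesssim\frac{1+\log(n/m)}{\log^2m}\qquad(2\le m\le n).
\end{equation}

\emph{Step 2: $n^{2/3}y_n$ is unbounded.} Suppose not. By \eqref{void} with $R=1$, we have $L_n\ge1/(2\theta_n)$ if $\theta_n\le\frac12$. Take $j=\lceil4\log_2m\rceil$ in Lemma \ref{sl}. Summing \eqref{kill1} over dyadic $w\ge m^3/4$,
\[ g_j\le m^3\,\PP(\tau_j<\infty)+\EE[1/\theta_{jm};\theta_{jm}\le m^{-3}]\lesssim m^32^{-j}+jm\cdot m^{-2}\to0. \]
Also $h_{jm}y_m\to0$ by \eqref{dips}. So Lemma \ref{sl} shows that $h$ is bounded, which is false.

\emph{Step 3: the lower bound on $y$.} By \eqref{rec} and Step 1,
\[ y(k)-y(k+1)\lesssim(\tfrac35)^k+\sum_{i\le k}(\tfrac35)^{k-i}\,y(i)/h(i). \]
By Step 2 the sequence $2^{2k/3}y(k)$ has infinitely many records. Since $\frac35\cdot2^{2/3}<1$, at a large record $k$ we get, for some $a<1$,
\begin{equation}\label{slow}
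y(k)-y(k+1)\lesssim y(k)\big(1/h(\lfloor k/2\rfloor)+a^k\big).
\end{equation}
Then $k+1$ is a record too, so \eqref{slow} holds for all large $k$. As $h(k)\gtrsim k$, it gives $y(2k)\gtrsim y(k)$ and $a^k\lesssim y(k)$.

Since $h$ is unbounded, Lemma \ref{sl} with $m=2^k$, and with $j\le m^2$ such that $g_j\le\frac14$, shows $h(3k)y(k)\gtrsim1$. Thus \eqref{slow} becomes $y(k)-y(k+1)\lesssim y(k)^2$, so $1/y(k)$ has bounded increments. Together with \eqref{tail},
\begin{equation}\label{orders}
y_n\asymp1/\log n,\qquad h_n\asymp\log n.
\end{equation}

\emph{Step 4: the tail of $\Theta$.} By \eqref{rec}, \eqref{haz} and \eqref{orders} we have $\sum_{j\ge k}d(j)\gtrsim1/k$. Since $d(j)\lesssim1/j^2$, some $j\in[k,Ck]$ has $d(j)\gtrsim1/k^2$. Apply \eqref{kill2} with $n=2^j$, where $k=\lceil\log_2N\rceil$. For $P_N(x)=\PP(\theta_N\le x)/x$ this gives
\[ P_N(x)\lesssim1\wedge\frac{\log^2N}{\log^2(1/x)}. \]
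In particular $\PP(\Theta\le x)\lesssim x$. Stopping when $\theta_t\le x$ for the first time shows $P_N(qxx')\le P_N(x)P_N(x')/q$. We have $P_N(N^{-C})\le q/2$ for a large $C$, and iteration yields
\begin{equation}\label{exptail}
\PP(\theta_N\le x)\lesssim x^{1+c/\log N}\qquad(0<x\le1).
\end{equation}
If $\PP(\Theta\le x)\le qx/2$ for some $x\le1$, the same iteration would bound $h_N$ uniformly in $N$. This proves the remaining lower bound.
\end{proof}

\section{Merging of bottlenecks}

\paragraph{4.1 The time after a bottleneck}
Let $\chi_{g,n}$ be the supremum, over all finite initial sets, of the $\PP_\Pi$-probability of being alive at time $g$ and extinct at time $n$. Let $B_g=\max_{0\le s\le g}M_{s,g}\ge1$.

\begin{lemma}\label{late}
For $2\le g\le n$ and $x\ge1$,
\[ \EE[\chi_{g,n}]\lesssim\frac{1+\log(n/g)}{\log^2g},\qquad\PP(B_g\le g/x)\lesssim x^{-3/4}. \]
\end{lemma}

\begin{proof}
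Let $s_0=0$ and $s_j=s_{j-1}+\lfloor g2^{-j}\rfloor$ for $j\le J=\lfloor\frac12\log_2g\rfloor$. Consider the leftmost individual at time $s_{j-1}$, and the first $j$ for which it has descendants at time $s_j$. This shows
\[ \chi_{g,n}\le\prod_{i\le J}(1-\theta_{s_{i-1},s_i})+\sum_{j\le J}(\theta_{s_{j-1},s_j}-\theta_{s_{j-1},n})\prod_{i<j}(1-\theta_{s_{i-1},s_i}). \]
The mean is at most $2^{-J}+\sum_j2^{1-j}\PP(\lfloor g2^{-j}\rfloor<\zeta\le n)$, and \eqref{haz} applies.

For the second bound we may assume that $x$ is large and $x\le g$. By (P2) we have $\EE M_{0,n}\ge(\theta v-o(1))n-n\pi_n$. As $M_{0,n}\le n+1$, it follows that $\PP(M_{0,n}\le\frac{n+1}2)\le\frac18$ for large $n$. Now let $t_j=\lfloor g2^{-j}\rfloor$ for $j\le J=\lfloor\frac14\log_2x\rfloor$. Except with probability $8^{-J}$, one of the independent variables $M_{t_j,t_{j-1}}$ exceeds $g2^{-J-1}$. Then $\max_{t\le g}M_{0,t}\ge\Theta g2^{-J-1}$ by \eqref{basic}. Reversal and Theorem \ref{order} give $\PP(B_g\le g/x)\lesssim8^{-J}+2^J/x$.
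\end{proof}

In the rest of this section $N$ is large and $k=\log N$. Let $\sigma=\min\{t:L_{0,t}\ge N\}$. By \eqref{kill1} and \eqref{haz} we have $\PP(\sigma\le2N)\lesssim k^{-2}$. By \eqref{comp} we have $L_{0,t}\lesssim N/\theta_{\sigma,t}$ for $\sigma\le t\le2N$. With \eqref{exptail} we obtain, for $x\ge1$,
\begin{equation}\label{Ltail}
\EE[e^{-3N/L_N}]\lesssim k^{-2},\qquad\PP(L_N\ge Nx)\lesssim k^{-2}x^{-1-c/k}.
\end{equation}
In particular $\EE[L_N;L_N\ge N]\lesssim N/k$.

Start the ladder times at $\sigma$. For $\sigma\le T\le2N$ let $\tau(T)$ be the last ladder time up to $T$, and $W_T=N/\theta_{\sigma,\tau(T)}$. Then $L_{0,T}\lesssim W_T$.

\begin{lemma}\label{dom}
Let $f_g$, $g\ge0$, be non-negative functions of $(p_t,U_t)_{t\ge1}$. Write $\tilde f_g$ for $f_g$ evaluated on the layers and uniform variables following $\tau(T)$. Then
\[ \sum_{T\le2N}\EE\big[W_T\tilde f_{T-\tau(T)};\sigma\le T\big]\lesssim\frac Nk\sum_{g\le2N}\EE f_g. \]
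\end{lemma}

\begin{proof}
Replace the last ladder time by a sum over all ladder times. Each is a stopping time. By \eqref{ladder} their total weight is at most $N\,\PP(\sigma\le2N)\cdot2h_{2N}\lesssim N/k$.
\end{proof}

\paragraph{4.2 Cutting an interval}
Let $A$ be large and $0\le a=O(1/k)$. We use the test function
\[ \varphi(L)=\varphi_N(L)=L\,(L/N)^{-a}e^{-vAN/L},\qquad\varphi(0)=0. \]
It is increasing and Lipschitz with an absolute constant. Moreover $\varphi(L)\le L$, and
\begin{equation}\label{small}
\varphi(L)\lesssim A^{-1/4}Ne^{-3N/L}\quad\text{for }L\le\sqrt AN.
\end{equation}
Put $f(n)=\EE\varphi(L_n)$ and
\[ m(n)=\frac2{n(n+1)}\sum_{i\le n}f(i),\qquad\Delta(n)=f(n)-n\,m(n-1). \]
Then
\begin{equation}\label{incr}
m(n)-m(n-1)=\frac{2\Delta(n)}{n(n+1)}.
\end{equation}
Let $T$ be independent of everything and uniform on $\{1,\ldots,N-1\}$. With $L=L_{0,N}$, $L'=L_{0,T}$ and $L''=L_{T,N}$ we have
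\[ \Delta(N)=\EE[\varphi(L)-\varphi(L')-\varphi(L'')]. \]

We shall use the bound
\begin{equation}\label{cross}
L\lesssim(L'\vee N)(L''\vee N)/B,\qquad B=\max_{T-2N\le s\le T}M_{s,T}.
\end{equation}
By \eqref{comp} it suffices to show $M_{s,T}\lesssim R\rho_{0,T}$ for $R=\lceil L'\vee N\rceil$. For $s<0$ this follows from \eqref{basic}. For $s\ge0$, the population started from $[0,R)$ is alive at time $s$ with probability at least $\frac12$. Its mean size at time $T$ therefore lies between $\frac12M_{s,T}$ and $4R\rho_{0,T}$.

\begin{lemma}\label{reduce}
Uniformly in large $A$,
\[ \big|\Delta(N)-\EE[\varphi(L);L',L''\ge N]\big|\lesssim\Big(A^{-1/4}+\frac{\log^2k}k\Big)\frac N{k^2}. \]
\end{lemma}

\begin{proof}
By \eqref{small} and \eqref{Ltail}, terms in which $\varphi$ has an argument below $\sqrt AN$ are within the error. By independence $\EE[L'+L'';L',L''\ge N]\lesssim N/k^3$. In view of reversal it remains to bound, on the event $L>\sqrt AN$, the mean of $L$ when $L',L''<N$, and the mean of $L-L'$ when $L'\ge N>L''$.

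\emph{Case 1: $L',L''<N$.} Let $\sigma'=\min\{t:L_{0,t}>24N\}$. We are on the event
\[ E=\{\sigma'\le N,\ L'<N,\ L_{T,\sigma'}<N\}, \]
which, given $T$, is determined at time $\sigma'$. By \eqref{comp} we have $\EE[L;E]\lesssim Nh_N\PP(E)$. Let $g=\lfloor N/k^2\rfloor$ and
\begin{align*}
E^+&=\{\theta_{s,s+N}<\tfrac12\text{ for }T\le s<T+g\},\\
E^-&=\{\rho_{s-N,s}<\tfrac12\text{ for }T-g<s\le T\}.
\end{align*}
These events are independent. By Lemma \ref{var}(a) and \eqref{haz} each has probability $O(k^{-2}\log k)$. On $E\setminus E^+$, \eqref{comp} forces $T<\sigma<T+g$. On $E\setminus E^-$ it forces the largest $s$ with $L_{s,\sigma'}\ge N$ to lie in $(T-g,T)$. Neither of these two times depends on $T$. Hence
\[ \PP(E)\lesssim k^{-4}\log^2k+(g/N)\,\PP(\sigma\le N)\lesssim k^{-4}\log^2k, \]
which suffices.

In the remaining cases $\sigma\le T$. Put $g=T-\tau(T)$, and let $\tau'$ be the ladder time following $\tau(T)$.

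\emph{Case 2: $L'\ge N>L''$ and $\tau'\le N$.} By \eqref{comp} and \eqref{cross},
\[ L\lesssim W_T\min\big(1/\theta_{\tau',\tau'+N},\,N/\tilde B_g\big). \]
Theorem \ref{order} gives $\EE[\Theta^{-1}\wedge x]\lesssim1+\log^+x$. So Lemma \ref{dom} bounds the mean of $L$ by a multiple of
\[ \frac1k\sum_{g\le N}\EE\big[1+\log^+(N/B_g);\,g<\tau_1\le N\big]. \]
The terms with $g<N/k^3$ are $O(k)$. For the others split according to whether $B_g>g/k^6$. By \eqref{haz} and Lemma \ref{late} they are $O(k^{-2}\log^2k+k^{-7/2})$. The total is $O(Nk^{-3}\log^2k)$.

\emph{Case 3: $L'\ge N>L''$ and $\tau'>N$.} Now $\theta_{\tau(T),N}>\frac14$, so $L\le48L'$. Moreover
\[ F_{0,T}(R)-F_{0,N}(R)\le F_{0,\tau(T)}(R)\,\tilde\chi_{g,2N}\le4F_{0,T}(R)\,\tilde\chi_{g,2N}. \]
Choose $R=\lceil\sqrt{NL'}\rceil$. Then \eqref{void} gives $1-L'/L\lesssim\tilde\chi_{g,2N}+\sqrt{N/L'}$, whence
\[ L-L'\lesssim W_T\tilde\chi_{g,2N}+\sqrt{NL}. \]
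By Lemmas \ref{dom} and \ref{late} the first term has mean $O(N/k^3)$. By \eqref{Ltail} the second has mean $O(A^{-1/4}N/k^2)$ on $\{L>\sqrt AN\}$.
\end{proof}

Define a measure $\mathbf Q$ and a variable $Z$ by
\[ d\mathbf Q=(k/N)^2L'L''\,1_{\{L',L''\ge N\}}\,d\PP,\qquad Z=\frac{NL}{L'L''}. \]
The mass of $\mathbf Q$ is bounded, and
\begin{equation}\label{Q}
\EE[\varphi(L);L',L''\ge N]=\frac N{k^2}\int\frac{\varphi(L)}L\,Z\,d\mathbf Q.
\end{equation}

\begin{lemma}\label{ui}
We have $\mathbf Q(Z>x)\lesssim x^{-3/2}$. For fixed $A$, uniformly in $n\le N$,
\[ f(n)=n\,m(N)+o(N/k),\qquad\EE[L_n;L_n\ge N]=n\,m^0+o(N/k), \]
where $m^0=O(1/k)$ is the value of $m(N)$ for $a=0$.
\end{lemma}

\begin{proof}
For a deterministic $T$ let $e_T=\EE[L_{0,T};L_{0,T}\ge N,B\le N/x]$. Shifting time by $T$ shows that $e_T$ increases with $T$. So for $T\le N$ it is at most its average over $(N,2N]$. Lemmas \ref{dom} and \ref{late} give
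\[ e_T\lesssim\frac1k\sum_{g\le2N}\PP(B_g\le N/x)\lesssim\frac Nk\,x^{-3/4}. \]
By \eqref{cross} we have $Z\lesssim N/B$ on $\{L',L''\ge N\}$. The reversed bound also holds, and it involves only the layers after $T$. Independence gives the first claim.

With Lemma \ref{reduce} and \eqref{Q} it follows that $\Delta(N)=O(N/k^2)$, uniformly in $A$. For $N/k\le n\le N$ the function $\varphi_N$ is a bounded multiple of $\varphi_n$ with $A$ replaced by $AN/n$. Thus $\Delta(n)=O(n/k^2)$, and \eqref{incr} yields $f(n)=n\,m(N)+O(nk^{-2}\log k)$. Smaller $n$ are covered by monotonicity. Finally, by \eqref{Ltail},
\begin{equation}\label{cutoff}
\EE\big|\varphi(L_n)-L_n(L_n/N)^{-a}1_{\{L_n\ge N\}}\big|\lesssim AN/k^2,
\end{equation}
which for $a=0$ gives the last claim.
\end{proof}

\begin{lemma}\label{merge}
For fixed $A$,
\[ \EE[\varphi(L);L',L''\ge N]=\frac{N\,m(N)^2}{2v}+o(N/k^2). \]
\end{lemma}

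\begin{proof}
\emph{Step 1: localization.} Fix $\varepsilon>0$ and a large integer $J$, and condition on $T$. Divide each of $(0,T]$ and $(T,N]$ into $J$ blocks of length at most $w=\lceil N/J\rceil$. Let $L^{(i)}$ and $n_i$ be the value of $L$ and the length of block $i$. We use the index $i$ for blocks before $T$ and $j$ for blocks after $T$.

We have $L'\ge\max_iL^{(i)}$, and the blocks are independent with $\PP(L^{(i)}\ge N)\lesssim k^{-2}$. So the negative part of
\[ L'1_{\{L'\ge N\}}-\sum_iL^{(i)}1_{\{L^{(i)}\ge N\}} \]
has mean $o(N/k)$. By Lemma \ref{ui} the difference itself has mean $o(N/k)$, hence so has its absolute value. The same holds for $L''$. Therefore $\mathbf Q$ differs by $o(1)$ in total variation from $\sum_{i,j}\mathbf Q_{ij}$, where
\[ d\mathbf Q_{ij}=(k/N)^2L^{(i)}L^{(j)}1_{\{L^{(i)},L^{(j)}\ge N\}}\,d\PP. \]
Outside a set of $\mathbf Q_{ij}$-measure $o(1)$ we have $L'\sim L^{(i)}$ and $L''\sim L^{(j)}$, and by \eqref{Ltail} both exceed $Ne^{\sqrt k}$. Under $\mathbf Q_{ij}$ the layers between the two blocks keep their original law.

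\emph{Step 2: two separated blocks.} Let the blocks be $(s_1,t_1]$ and $(s_2,t_2]$, with $t_1\le T-\varepsilon N$ and $s_2\ge T+\varepsilon N$, and put $\ell=s_2-t_1$. We claim that outside a set of $\mathbf Q_{ij}$-measure $o(1)$
\begin{equation}\label{product}
1/Z=v\ell/N+O(1/J)+o(1).
\end{equation}
By the law of large numbers for $D$ we may assume that a half-line edge across $(t_1,s_2]$ deviates by more than $w$ from its linear prediction with $\PP_\Pi$-probability $o(1)$. By Lemma \ref{late} we may assume that, uniformly in the initial set at time $t_1$, survival to $T$ followed by extinction by $s_2$ has $\PP_\Pi$-probability $o(1)$. We assume the reversed statement as well. In this step all probabilities are taken given such a $\Pi$.

Let $R=\lfloor kN\rfloor$, and let $X$ be the set of descendants of $[0,R)$ at time $t_1$. By \eqref{void}, both $F_{0,t_1}(R)$ and $F_{0,T}(R)$ are $\sim R/L'$, and $F_{0,N}(R)\sim R/L$. Thus $X$, if non-empty, has descendants at time $s_2$ with conditional probability $1-o(1)$.

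If $\operatorname{diam}X>2w$, two open paths in block $i$ start in $[0,R+N)$ more than $w$ apart. Conditioning on the leftmost start shows that this has probability $O((R/L')^2)$. Its contribution to $F_{0,N}(R)$ is $O(R^3/(L'^2L''))=o(RN/(L'L''))$. So let $\emptyset\ne X\subset[x,x+2w]$.

For the upper bound, the descendants of $X$ at time $s_2$ always lie in an interval of length $O(N)$. With probability $1-o(1)$ they lie in one of length $v\ell+O(w)$. By \eqref{void} they survive block $j$ with probability at most $(v\ell+O(w)+o(N))/L''$.

For the lower bound let $V=[x+\alpha\ell+4w,\,x+(1-\alpha)\ell-4w]$ in layer $s_2+1$. An open path in $(s_2,N]$ starts in $V$ with probability $O(N/L'')$, independently of the earlier layers. By \eqref{void} an open path in $(T,N]$ meets $V$ with probability at least $(1-o(1))|V|/L''$. By the reversed bound on late extinction, the same holds for $(t_1,N]$, up to an error $o(N/L'')$. By (P2) such a path can be joined to $X$, unless $X$ dies before $s_2$ or one of the two edges deviates. These exceptions involve only the layers up to $s_2$, so they cost $o(R/L')\,O(N/L'')$.

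Altogether $F_{0,N}(R)=R\,(v\ell+O(w)+o(N))/(L'L'')$, which is \eqref{product}.

\emph{Step 3: summation.} In the situation of Step 2 we have $L/N=Z(L'/N)(L''/N)$ and $a\to0$, so
\[ \frac{\varphi(L)}L=\frac{\varphi(L^{(i)})}{L^{(i)}}\,\frac{\varphi(L^{(j)})}{L^{(j)}}+o(1). \]
By Lemma \ref{ui} the integrand in \eqref{Q} is uniformly integrable, and the pairs of blocks excluded in Step 2 have total measure $O(\varepsilon+1/J)+o(1)$. Hence \eqref{Q} is approximated by the average over $T$ of $\sum_{i,j}f(n_i)f(n_j)/(v\ell)$, summed over the separated pairs. The error is $o(N/k^2)$ as $N\to\infty$, then $J\to\infty$, then $\varepsilon\to0$. As $f(n)=n\,m(N)+o(N/k)$, this is a Riemann sum for
\[ \frac{m(N)^2}v\cdot\frac1N\int_0^N\!\!\int_0^T\!\!\int_T^N\frac{dt\,ds}{t-s}\,dT=\frac{N\,m(N)^2}{2v}.\qedhere \]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{profile}}

Let $\kappa\to\infty$. For $s>0$, $\lambda\ge0$ and $N=\lfloor e^{\kappa s}\rfloor$ define
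\[ Y_\kappa(s)=\frac{\kappa\,y_N}\theta,\qquad\Phi_\kappa(s,\lambda)=\frac{2\kappa}{vN(N+1)}\sum_{n\le N}\EE\big[L_n(L_n/N)^{-\lambda/\kappa};L_n\ge N\big]. \]
We first express late extinction through $\Lambda(n,w)=\EE\exp(-w/L_{\lfloor n\rfloor})$.

\begin{lemma}\label{hazard}
For fixed small $\beta>0$ and $0<s_1<s_2$,
\[ \frac\kappa\beta\int_{e^{\kappa s_1}}^{e^{\kappa s_2}}\Lambda(\beta t,vt)\,\frac{dt}t=(1+O(\beta))\big(Y_\kappa(s_1)-Y_\kappa(s_2)\big)+o(1). \]
\end{lemma}

\begin{proof}
Fix $\gamma\in[\beta/2,2\beta]$, and let $n=\lfloor\gamma t\rfloor$ and $k=\log t$. We show
\begin{align*}
\PP(t<\zeta\le t+n)&\ge(\theta-o(1))\,\Lambda\big(\gamma t,(v+3\beta)t\big),\\
\PP(t<\zeta\le t+n)&\le(\theta+o(1))\,\Lambda\big((1+2\beta)\gamma t,(v-3\beta)t\big)+o(k^{-2}).
\end{align*}
This suffices. Indeed, in each line choose $\gamma=\beta(1+O(\beta))$ so that the arguments of $\Lambda$ have ratio $\beta/v$, and integrate against $dt/t$. The left side gives $\log(1+\gamma)\PP(e^{\kappa s_1}<\zeta\le e^{\kappa s_2})$. All boundary terms are $O(\kappa^{-2})$ by \eqref{haz} and \eqref{Ltail}.

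With probability $\theta-o(1)$ the set $\eta_t$ is non-empty and spans at most $(v+\beta)t$ sites. So the lower bound follows from \eqref{void}.

For the upper bound let $g=\lfloor\beta n\rfloor$ and $T=t-g$. Let $V=[(\alpha+\beta)T,(1-\alpha-\beta)T]$ in layer $T+1$, so that $|V|\ge(v-3\beta)t$. By (P2), if $t<\zeta\le t+n$, then one of the following holds.
\begin{itemize}
\item[(i)] $V\not\subset[D_T+1,T-1-D_T']$.
\item[(ii)] No open path in $(T-g,t+n]$ meets $V$.
\item[(iii)] An open path in $(T-g,t+n]$ meets $V$, but none in $(0,t+n]$ does.
\end{itemize}
Event (i) has probability $o(1)$ and is determined at time $T$. By Lemma \ref{late} it contributes $o(k^{-2})$. Event (ii) is independent of $\{\zeta>T-g\}$, and by \eqref{void} it gives the main term.

Given $\Pi$, event (iii) has probability at most $\chi^-$, a reversed copy of $\chi_{g,T}$ built on the layers up to $T$. The event $t<\zeta\le t+n$ has probability at most $\chi^+$, a copy of $\chi_{g,g+n}$ built on the later layers. By (P1) and \eqref{nbu} it also has probability at most $2G^2$, where $G=G_{2t}(\lfloor t/4\rfloor)$. The variables $\chi^-,\chi^+,G$ have means $O(k^{-2})$, and the first two are independent. So for every $\varepsilon>0$
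\begin{align*}
\EE[\chi^-\wedge\chi^+\wedge2G^2]&\le2\varepsilon\,\EE G+\varepsilon^2\,\PP(G>\varepsilon)+\PP(\chi^->\varepsilon^2)\,\PP(\chi^+>\varepsilon^2)\\
&\lesssim\varepsilon k^{-2}+\varepsilon^{-4}k^{-4}.
\end{align*}
Thus (iii) contributes $o(k^{-2})$.
\end{proof}

\begin{lemma}\label{limit}
Every sequence $\kappa\to\infty$ has a subsequence along which $Y_\kappa\to Y$ and $\Phi_\kappa\to\Phi$ pointwise, with the following properties. The function $Y$ is locally Lipschitz, $\Phi(s,\lambda)=\int_0^\infty e^{-\lambda x}f(s,x)\,dx$, and with $y=-Y'$
\begin{equation}\label{bounds}
c/s\le Y(s)\le C/s,\qquad0\le y(s)\le C/s^2,\qquad0\le f(s,x)\le Cs^{-2}e^{-cx/s}.
\end{equation}
Moreover, in the integrated sense on $(0,\infty)$,
\begin{equation}\label{ricc}
\partial_s\Phi=\Phi^2+\lambda\Phi-y.
\end{equation}
\end{lemma}

\begin{proof}
Fix $A$ and $\lambda$, put $a=\lambda/\kappa$, and let $s$ range in a compact subset of $(0,\infty)$. Let $m_N$ be $m(N)$ computed with $\varphi_N$. By \eqref{cutoff} we have $\Phi_\kappa=\kappa m_N/v+o(1)$.

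Passing from $m_{N-1}$ to $m_N$ changes both the length of the interval and the test function. The first change is given by \eqref{incr} and Lemmas \ref{reduce} and \ref{merge}. For the second,
\[ \partial_N\varphi_N(L)=\frac aN\varphi_N(L)-vA\,e^{-vAN/L}(L/N)^{-a}. \]
By \eqref{Ltail}, omitting the last factor $(L/N)^{-a}$ changes the mean by $o(\kappa^{-2})$. Replacing differences by derivatives and sums by integrals costs $O(N^{-2})$ in $m_N-m_{N-1}$. Therefore
\begin{multline*}
N(m_N-m_{N-1})=\frac{m_N^2}v+a\,m_N-2vA^2\int_0^{1/A}\Lambda(\beta AN,vAN)\,d\beta\\+\big(O(A^{-1/4})+o(1)\big)\kappa^{-2}.
\end{multline*}
The right side is $O(\kappa^{-2})$, so $\Phi_\kappa$ is asymptotically equicontinuous in $s$. Multiply by $\kappa/(vN)$ and sum over $N$. We apply Lemma \ref{hazard} and dominated convergence in $\beta$, noting that $2A^2\int_0^{1/A}\beta\,d\beta=1$. As $A$ is arbitrary,
\[ \Phi_\kappa(s_2,\lambda)-\Phi_\kappa(s_1,\lambda)=\int_{s_1}^{s_2}(\Phi_\kappa^2+\lambda\Phi_\kappa)\,ds-Y_\kappa(s_1)+Y_\kappa(s_2)+o(1). \]

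By \eqref{Ltail}, $\Phi_\kappa(s,\cdot)$ is the Laplace transform of a measure giving mass at most $C\kappa^{-1}s^{-2}e^{-cx/s}$ to $[x,x+1/\kappa]$. Together with \eqref{haz} and \eqref{orders} this gives compactness and \eqref{bounds}.
\end{proof}

Equation \eqref{ricc} is the Laplace transform of the Derrida--Retaux equation. The conservation law for the first moment used below has its discrete ancestor in \cite{cegm}, and Laplace transforms of self-similar solutions are studied in \cite{cdds}. No self-similarity is assumed here.

\begin{lemma}\label{liouville}
Properties \eqref{bounds} and \eqref{ricc} imply $Y(s)=2/s$ and $f(s,x)=2s^{-2}e^{-2x/s}$.
\end{lemma}

\begin{proof}
By analyticity \eqref{ricc} extends to $\operatorname{Re}\lambda>-c/s$. The moments $\mu_j(s)=\int x^jf(s,x)\,dx\lesssim s^{j-1}$ therefore satisfy
\[ \mu_0'=\mu_0^2-y,\qquad\mu_1'=\mu_0(2\mu_1-1),\qquad\mu_3'=2\mu_0\mu_3+3\mu_2(2\mu_1-1). \]
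The first equation gives $\mu_0(s)=Y(s)-\int_s^\infty\mu_0^2$. If $\int_1^\infty\mu_0$ were finite, the last term would be $o(1/s)$, and then $\mu_0\gtrsim1/s$ for large $s$, a contradiction.

Hence $b(s)=\exp(-\int_1^s\mu_0)$ tends to $0$ as $s\to\infty$. Since $(2\mu_1-1)b^2$ is constant and $\mu_1$ is bounded, $\mu_1\equiv\frac12$. Then $\mu_3b^2$ is constant as well. H\"older's inequality gives $\mu_3\ge\mu_1^3/\mu_0^2\gtrsim s^2$, and we conclude that $b(s)\asymp1/s$ on $(0,\infty)$.

For $\operatorname{Re}\lambda>-c/(2s)$ put
\[ \psi(s,\lambda)=b(s)\exp\int_0^s\big(\Phi(r,0)-\Phi(r,\lambda)\big)\,dr. \]
The integrand is $O(|\lambda|)$. With primes denoting derivatives in $s$, we have $\psi'=-\Phi\psi$, and \eqref{ricc} becomes the linear equation
\begin{equation}\label{lin}
\psi''=\lambda\psi'+y\psi.
\end{equation}
Solving \eqref{lin} from arbitrarily small initial times extends $\psi(s,\cdot)$ to an entire function.

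Fix $s$, let $|\lambda|$ be large and put $s_0=c/(4|\lambda|)$. Then $|\psi(s_0,\lambda)|\asymp1/s_0$ and $|\psi'(s_0,\lambda)|\lesssim1/s_0^2$. If $\operatorname{Re}\lambda\ge0$, then $|\psi'|\le\mu_0|\psi|$, so $|\psi(s,\lambda)|=O(|\lambda|^2)$. If $\operatorname{Re}\lambda<0$, then for $r\ge s_0$
\[ \psi'(r)=e^{\lambda(r-s_0)}\psi'(s_0)+\int_{s_0}^re^{\lambda(r-z)}y(z)\psi(z)\,dz, \]
whence $|\psi'(r)|\le|\psi'(s_0)|+\int_{s_0}^rCz^{-2}|\psi(z)|\,dz$. Comparison with the corresponding equality gives $|\psi(s,\lambda)|\lesssim s_0^{-1}(s/s_0)^p$, where $p>1$ solves $p(p-1)=C$. By Liouville's theorem $\psi(s,\cdot)$ is a polynomial.

For real $\lambda\to\infty$ we have $\int_{s_0}^s\Phi(r,\lambda)\,dr\lesssim\int_{s_0}^\infty(r^2\lambda)^{-1}dr=O(1)$. So $\psi(s,\lambda)\asymp\lambda$, and the degree is one: $\psi=a(s)\lambda+b(s)$ with $a(s)>0$. Comparing coefficients in \eqref{lin} gives
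\[ a'=0,\qquad b'=-ya,\qquad b''=yb. \]
Since $b$ and $Y$ vanish at infinity, $b=aY$, and so $Y''=-YY'$. Thus $Y'+Y^2/2$ is constant, and the constant is $0$ by \eqref{bounds}. As $Y(s)\asymp1/s$ near $0$, we get $Y=2/s$. Finally $\Phi=-\psi'/\psi=2s^{-2}/(\lambda+2/s)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{profile}]
Lemma \ref{surv} gives $\theta>0$. By Lemmas \ref{limit} and \ref{liouville}, $Y_\kappa(1)\to2$ and $\Phi_\kappa(1,\lambda)\to2/(\lambda+2)$. Take $\kappa=\log n$. The first limit says $y_n\sim2\theta/\log n$, which is Theorem \ref{main}. By Lemma \ref{ui} and \eqref{cutoff}, the second says
\[ \frac{\log n}{vn}\,\EE\big[L_n(L_n/n)^{-\lambda/\log n};L_n\ge n\big]\to\frac2{\lambda+2}\qquad(\lambda\ge0). \]
The continuity theorem for Laplace transforms gives Theorem \ref{profile}.
\end{proof}

\end{document}
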